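\documentclass[12pt,reqno]{amsart}
\usepackage[scale=0.84]{geometry}
\usepackage{amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\dd}{\mathrm{d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title[Collisions in space: extinction and compact support]{Branching with collisions in space: exact tests for extinction, compact support and positivity of the stochastic heat equation}
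\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when nonnegative solutions of $\partial_tU=\frac12\Delta U+b(U)+\sigma(U)\dot W$ can vanish. Let the noise be space-time white on the line, let $b(u)=O(u)$ at zero, and let $\sigma(u)$ increase and $\sigma(u)/u$ decrease near zero, up to constants. Compactly supported data stay compactly supported if and only if $\int_{0+}u\,\sigma(u)^{-2}\dd u<\infty$. Extinction in finite time is possible if and only if $\int_{0+}u^3\sigma(u)^{-4}\dd u<\infty$, and otherwise the solution is strictly positive everywhere. This closes the gap between Mueller's positivity theorem and the compact support theorems of Mueller--Perkins and Shiga. It also uncovers a third regime, in which the solution is positive at every point of space until it vanishes everywhere at once. We find the spatial decay of the solution in that regime. The tests hold for all weak solutions, and have counterparts for Riesz noises in every dimension. The equation is the spatial form of the diffusion in Laplace duality with a continuous-state branching process with collisions (CBC), and we deduce when CBCs with migration come down from infinity.
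\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Consider a population whose members move, reproduce, and collide when they meet. If positions are ignored, its size is modelled by the \emph{continuous-state branching process with collisions} $\mathrm{CBC}(\Sigma,\Psi)$ of Foucart and Vidmar \cite{FV}. This is the Markov process $Z$ with generator $z^2\mathrm L^\Sigma+z\mathrm L^\Psi$, where $\mathrm L^\Sigma$ and $\mathrm L^\Psi$ generate spectrally positive L\'evy processes with Laplace exponents $\Sigma$ and $\Psi$. The branching mechanism $\Psi$ is arbitrary. The collision mechanism is nonzero and has the form
\begin{equation}\label{eq:Sigma}
\Sigma(x)=\frac{a^2}{2}x^2+\frac c2x+\int_0^\infty(e^{-xh}-1+xh)\,\eta(\dd h),\qquad c\ge0,\quad \int_0^\infty h\wedge h^2\,\eta(\dd h)<\infty .
\end{equation}
When $Z$ does not explode, it is in Laplace duality with a diffusion $U$:
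\begin{equation}\label{eq:duality}
\EE_z[e^{-xZ_t}]=\EE_x[e^{-zU_t}],\qquad \dd U_t=-\Psi(U_t)\dd t+\sqrt{2\Sigma(U_t)}\,\dd B_t .
\end{equation}
As $z\to\infty$, the common value tends to $\PP_x(U_t=0)$. Collisions can therefore bring an infinite population down to a finite size exactly when $U$ can vanish. The classification of the boundary $\infty$ is left open in \cite{FV}, where critical collisions ($c=0$) are singled out as the delicate case.

For a single diffusion, vanishing is decided by Feller's test. Once individuals migrate, $U$ becomes a solution of a stochastic heat equation, and no such test is available. The question of when that equation can vanish goes back to the early 1990s. With noise coefficient $u^q$, solutions are strictly positive for $q\ge1$ \cite{Mueller} and compactly supported for $q<1$ \cite{MP,Shiga}. Our aim is to find the exact dividing line. It turns out that there are two.

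\subsection{A stochastic equation}\label{sec:equation}
We study
\begin{equation}\label{eq:SHE}
\partial_tU=\tfrac12\Delta U+b(U)+\sigma(U)\dot W,\qquad t\geq0,\ x\in\RR^d .
\end{equation}
The Gaussian noise $W$ is white in time with respect to a filtration $(\FF_t)$ satisfying the usual conditions. Its spatial covariance is $\mathcal Q(\varphi)=\int\varphi\,(\Gamma*\varphi)\,\dd x$, where one of the following holds:
\begin{itemize}
\item \emph{white noise}: $d=1$ and $\Gamma=\delta_0$, in which case we put $\alpha:=1$;
\item \emph{Riesz noise}: $d\ge1$ and $\Gamma(x)=|x|^{-\alpha}$ with $0\le\alpha<\min(2,d)$.
\end{itemize}
The coefficients $b,\sigma$ are continuous on $[0,\infty)$, with $\sigma(0)=0$. We assume that, for some $L\ge1$,
\begin{align}
&-Lu(1+u)\le b(u)\le Lu,\qquad 0<\sigma(u)\le L(1+u), && u>0,\tag{H1}\label{H1}\\
&L^{-1}\sigma(v)\le\sigma(u)\le L\,\frac uv\,\sigma(v), && 0<v\le u\le1.\tag{H2}\label{H2}
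\end{align}
Condition \eqref{H2} says that, up to constants, $\sigma(u)$ increases and $\sigma(u)/u$ decreases near zero. It holds for every concave $\sigma$ satisfying \eqref{H1}. Both conditions hold for $\sigma=\sqrt{2\Sigma}$ and $b=-\Psi$ when $\Psi'(0+)>-\infty$, because $\Sigma$ increases, $\Sigma(x)/x^2$ decreases, and $\Psi$ is convex with at most quadratic growth.

Let $p_t$ and $P_t$ be the heat kernel and the heat semigroup, and let $\|\cdot\|_p$ be the norm of $L^p(\PP)$. A \emph{solution} is a nonnegative, continuous, adapted field, on any filtered space carrying such a noise, such that $\sup_{t\le T,x}\|U_t(x)\|_p<\infty$ for all $p,T<\infty$ and
\[
U_t(x)=P_tU_0(x)+\int_0^tP_{t-s}b(U_s)(x)\,\dd s+\int_0^t\!\!\int p_{t-s}(x-y)\sigma(U_s(y))\,W(\dd s,\dd y).
\]
Solutions are constructed by compactness arguments, see \cite{Shiga,MPS} and Lemma~\ref{lem:lattice} below. We never use uniqueness.

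\subsection{Highlights}
Everything is expressed through the length
\begin{equation}\label{eq:ell}
\ell(u):=\Big(\frac{u}{\sigma(u)}\Big)^{\nu},\qquad \nu:=\frac2{2-\alpha}.
\end{equation}
Where the solution has height $u$, this is the scale on which the noise competes with the Laplacian. Heuristically, the solution loses a constant factor over a distance $\ell(u)$, or over a time $\ell(u)^2$. The distance and the time needed to reach zero should then be
\begin{equation}\label{eq:I}
\II_1:=\int_0^1\ell(u)\,\frac{\dd u}u\qquad\text{and}\qquad\II_2:=\int_0^1\ell(u)^2\,\frac{\dd u}u .
\end{equation}
Theorem~\ref{thm:main} confirms this: compact support is equivalent to $\II_1<\infty$, and the possibility of extinction to $\II_2<\infty$. For white noise,
\[
\II_1=\int_0^1\frac{u}{\sigma(u)^2}\,\dd u,\qquad \II_2=\int_0^1\frac{u^3}{\sigma(u)^4}\,\dd u .
\]
The first integral is Feller's test for $\dd X=\sigma(X)\dd B$ to reach zero. In space it governs the support, while extinction occurs under a strictly weaker condition. Theorem~\ref{thm:profile} describes the solution between the two thresholds. Theorem~\ref{thm:CBC} translates the results to CBCs.

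The proof rests on two estimates at the scale $\ell$. For the lower bound, we show that the logarithmic loss of the solution across one space-time cell has finite moments of all orders, and we add these losses along paths. Using a law of large numbers here, and not requiring every cell to be good, is what avoids logarithmic corrections. For the upper bound, we show that the integral of the square root of a local average of $U$ is dissipated at rate $\ell^{-2}$. Both estimates are applied on the ranges $e^{-2^{k+1}}\le u\le e^{-2^k}$. They lose only constant factors there, which do not affect \eqref{eq:I}.

\subsection{Literature overview and available examples}
Strict positivity is due to Mueller \cite{Mueller}; see Shiga \cite{Shiga} for Lipschitz coefficients and Chen and Huang \cite{CH} for coloured noise. The compact support property was proved by Iscoe \cite{Iscoe} for super-Brownian motion, by Shiga \cite{Shiga} for $q\le1/2$, and by Mueller and Perkins \cite{MP} for all $q<1$. See also Krylov \cite{Kry97} and, for coloured noise, Han, Kim and Yi \cite{HKY23}.

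The closest earlier work is \cite{HKY24}. For white noise and $\sigma(u)=u\log^\beta(1/u)$ near zero, Han, Kim and Yi obtain strict positivity when $\beta<1/4$ and compact support when $\beta$ is large, leaving a range of exponents undecided. Positivity for $\beta<1/4$ is also proved on the torus in \cite{CHT}. We find that the thresholds are $1/4$ and $1/2$. To our knowledge, no necessary and sufficient condition was known for \eqref{eq:SHE}, and the intermediate regime had not been observed for it.

Two older pairs of tests serve as a guide. For the deterministic equation with absorption $g(u)$, the relevant integrals are $\int_{0+}\dd u/g(u)$ and $\int_{0+}\dd u/\sqrt{ug(u)}$, see \cite{Kal,Vaz}. Our white noise tests are those of $g(u)=\sigma(u)^4/u^3$. This agrees with the typical decay $e^{-\lambda^4t/24}$ of the solution when $\sigma(u)=\lambda u$ \cite{ACQ}. For superprocesses without interaction, Grey's condition for extinction \cite{Grey} likewise differs from Sheu's condition for a compact range \cite{Sheu}.

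Lemma~\ref{lem:step} below, and its iteration over small steps, is Mueller's argument \cite{Mueller,Shiga}. The square root in Lemma~\ref{lem:lyap} comes from the fractional moment method for directed polymers \cite{CV,Lacoin}; see \cite{KKMS} for dissipation with Lipschitz coefficients. Laplace duality for stochastic heat equations appears in \cite{Mytnik,HT}, and its theory without space is developed further in \cite{FV25,FR}. For the separate question of uniqueness, see \cite{MyP,Han}.

\subsection{Article structure}
Section~\ref{sec:results} states the results, and Section~\ref{sec:prelim} collects standard estimates. Lower bounds on $U$ are proved in Section~\ref{sec:positive} and upper bounds in Section~\ref{sec:vanish}. Section~\ref{sec:dual} treats CBCs with migration.

\section{Main results}\label{sec:results}
We assume \eqref{H1} and \eqref{H2} throughout. Unless stated otherwise, $U$ is any solution whose initial value $f$ is deterministic, continuous, nonnegative, compactly supported and not identically zero. Its extinction time is
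\[
\zeta:=\inf\{t\geq0:U_t\equiv0\},
\]
and $U_t\equiv0$ for all $t\ge\zeta$ (Section~\ref{sec:moments}). We write $B(x,r)$ for closed balls.

\subsection{Classification of the null state}
\begin{theorem}\label{thm:main}\leavevmode
\begin{enumerate}[(i)]
\item If $\II_2=\infty$, then a.s.\ $U_t(x)>0$ for all $t>0$ and all $x\in\RR^d$.
\item If $\II_2<\infty$, then $\PP(\zeta\le T)>0$ for every $T>0$.
\item If $\II_1=\infty$, then a.s.\ $U_t(x)>0$ for all $t\in(0,\zeta)$ and all $x\in\RR^d$.
\item If $\II_1<\infty$, then a.s.\ $\bigcup_{t\le T}\operatorname{supp}U_t$ is bounded for every $T<\infty$.
\end{enumerate}
\end{theorem}

By \eqref{H2}, $\ell$ is bounded on $(0,1]$, so $\II_1<\infty$ implies $\II_2<\infty$. There are thus exactly three regimes.
\begin{center}
\begin{tabular}{c|c|c}
Condition & Support of $U_t$ for $0<t<\zeta$ & Extinction in finite time\\ \hline
$\II_2=\infty$ & $\RR^d$ & impossible\\
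$\II_2<\infty=\II_1$ & $\RR^d$ & possible\\
$\II_1<\infty$ & compact & possible
\end{tabular}
\end{center}

\begin{example}\label{ex:log}
Let $\sigma(u)\asymp u\log^\beta(1/u)$ near zero, with $\beta\ge0$. Then $\II_2<\infty$ if and only if $\beta>(2-\alpha)/4$, and $\II_1<\infty$ if and only if $\beta>(2-\alpha)/2$. For white noise the three regimes are
\[
\beta\le\tfrac14,\qquad \tfrac14<\beta\le\tfrac12,\qquad \beta>\tfrac12 .
\]
All three arise from critical collision mechanisms. Indeed, if $c=0$, $\beta>0$ and $\eta(\dd h)=h^{-3}(\log h)^{2\beta-1}\one_{\{h>e\}}\dd h$ in \eqref{eq:Sigma}, then $\Sigma(x)\asymp x^2\log^{2\beta}(1/x)$ near zero. Subcritical collisions ($c>0$) always fall in the third regime.
\end{example}

\subsection{The intermediate regime}
Between the thresholds, the noise alone dictates the spatial decay. Put
\[
\mathcal R(\eps):=\int_\eps^1\ell(u)\,\frac{\dd u}{u}.
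\]

\begin{theorem}\label{thm:profile}
Assume $\II_2<\infty=\II_1$. There are deterministic constants $0<c<C<\infty$, not depending on $f$ or on time, such that a.s., for every $t\in(0,\zeta)$ and all sufficiently small $\eps>0$,
\[
B(0,c\,\mathcal R(\eps))\subset\{x:U_t(x)\ge\eps\}\subset B(0,C\,\mathcal R(\eps)).
\]
\end{theorem}

In Example~\ref{ex:log} with white noise, this gives, as $|x|\to\infty$,
\[
\log\frac1{U_t(x)}\asymp|x|^{1/(1-2\beta)}\quad\text{if }\tfrac14<\beta<\tfrac12,\qquad \log\log\frac1{U_t(x)}\asymp|x|\quad\text{if }\beta=\tfrac12 .
\]

\subsection{Coming down from infinity of CBCs with migration}\label{sec:CBCresult}
Let $\Sigma$ be as in \eqref{eq:Sigma} and assume $\Psi'(0+)>-\infty$. For a mesh $\delta\in(0,1]$, we define a population $Z$ on $\delta\ZZ$ that evolves in periods of length $\mathsf h:=\delta^2/2$. In each period, every site first keeps half of its mass and sends a quarter to each neighbour. The masses then evolve for a time $\mathsf h$ as independent $\mathrm{CBC}(\Sigma/\delta,\Psi)$ processes. The factor $1/\delta$ makes the collision rate of an individual proportional to the local density.

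Let $J$ be an interval with nonempty interior, possibly unbounded. Denote by $Z^{\delta,n,J}_t$ the population after $\lfloor t/\mathsf h\rfloor$ periods, started with mass $n\delta$ at each site of $J$ and none elsewhere. Write $\langle Z,f\rangle=\sum_xZ(x)f(x)$.

\begin{theorem}\label{thm:CBC}
Fix $t>0$ and $f$ as above. Every sequence of meshes tending to $0$ has a subsequence along which, for every $J$, the iterated limit in law
\[
Y_J:=\lim_{n\to\infty}\lim_{\delta\to0}\langle Z_t^{\delta,n,J},f\rangle
\]
exists in $[0,\infty]$. Along any such subsequence the following hold.
\begin{enumerate}[(i)]
\item If $\int_{0+}x^3\,\Sigma(x)^{-2}\dd x<\infty$, then $Y_J<\infty$ a.s. Otherwise $Y_J=\infty$ a.s.
\item If $\int_{0+}x\,\Sigma(x)^{-1}\dd x=\infty$, then the law of $Y_J$ does not depend on $J$. Otherwise $Y_{[R,\infty)}\to0$ in probability as $R\to\infty$.
\end{enumerate}
\end{theorem}

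\begin{remark}
Take $\Psi=0$. By \eqref{eq:duality} and Feller's test, the CBC without space comes down from infinity if and only if $\int_{0+}x/\Sigma(x)\,\dd x<\infty$. In the intermediate regime it therefore stays infinite, whereas the spatial population comes down. In the same regime, an infinite density on an arbitrarily short interval has the same effect as an infinite density on the whole line.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main}(ii) asserts positive probability, as does the extinction criterion for CBCs in \cite{FV}. We do not study when extinction is certain. Branching mechanisms with $\Psi'(0+)=-\infty$ are not covered, and we do not construct the limit of $Z^{\delta,n,J}$ as a measure-valued process.
\end{remark}

\section{Scales, moments and comparison}\label{sec:prelim}
From now on, $c$ and $C$ denote positive constants that may change from line to line. They do not depend on the choice of solution.

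\subsection{Scales}
Note that $\ell(\eps)^{-1/\nu}=\sigma(\eps)/\eps$. By \eqref{H1} and \eqref{H2}, there is $c_*>0$ such that for all $\eps\in(0,1]$,
\begin{align}
\sigma(u)&\le r^{-1/\nu}(u+\eps)&&\text{for } u\ge0 \text{ and } 0<r\le c_*\ell(\eps),\label{eq:up}\\
\sigma(u)&\ge L^{-1}\ell(\eps)^{-1/\nu}u&&\text{for }0\le u\le\eps .\label{eq:low}
\end{align}
For \eqref{eq:up}, treat separately the cases $u\le\eps$, $\eps\le u\le1$ and $u\ge1$, using $\sigma(1)\le L\sigma(\eps)/\eps$ in the last one. Put
\[
H_k:=2^k,\qquad \eps_k:=e^{-H_k},\qquad \ell_k:=\ell(\eps_k),\qquad k\ge0 .
\]
Since $\ell(v)\le L^\nu\ell(u)$ for $v\le u\le1$, the integral $\int_{\eps_{k+1}}^{\eps_k}\ell(u)^i\,\dd u/u$ lies between $cH_k\ell_{k+1}^i$ and $CH_k\ell_k^i$, for $i=1,2$. Hence
\begin{equation}\label{eq:condense}
\II_i<\infty\iff\sum_kH_k\ell_k^i<\infty,\qquad\qquad \mathcal R(\eps)\asymp\sum_{j\le k}H_j\ell_j\quad\text{for }\eps\in[\eps_{k+1},\eps_k].
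\end{equation}

The change of variables $(t,x)\mapsto(s+r^2t,z+rx)$ preserves the form of \eqref{eq:SHE} and the law of the noise. It multiplies the drift by $r^2$ and the noise coefficient by $r^{1/\nu}$. We refer to this as \emph{scaling}.

\subsection{Moments and regularity}\label{sec:moments}
For predictable fields $g_0,g$ on $[0,T]\times\RR^d$, let
\[
S_t(x)=\int_0^t\!\!\int p_{t-s}(x-y)g_s(y)W(\dd s,\dd y),\qquad Y_t=\int_0^tP_{t-s}g_{0,s}\,\dd s+S_t .
\]
We have $\mathcal Q(p_t)=Ct^{-\alpha/2}$. The following bounds are standard consequences of the Burkholder and Minkowski inequalities \cite{Dalang,SS}. There is $\gamma=\gamma(\alpha)\in(0,1/6]$ such that, for $p\ge2$,
\begin{align}
\|S_t(x)\|_p^2&\le C\int_0^t(t-s)^{-\alpha/2}\sup_y\|g_s(y)\|_p^2\,\dd s,\label{eq:BDG}\\
\|Y_t(x)-Y_{t'}(x')\|_p&\le C\sup_{s,y}\big(\|g_{0,s}(y)\|_p+\|g_s(y)\|_p\big)\,(|t-t'|+|x-x'|)^{3\gamma}.\label{eq:holder}
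\end{align}
Since $U\ge0$ and the drift is at most $LU$, Gronwall's lemma gives
\begin{equation}\label{eq:moments}
\sup_{t\le T,x}\|U_t(x)\|_p\le C\big(1+\sup_x\|U_0(x)\|_p\big),\qquad \EE[U_t\,|\,\FF_s]\le e^{L(t-s)}P_{t-s}U_s .
\end{equation}
These bounds are unchanged if a nonpositive term is added to the drift.

\begin{lemma}\label{lem:reg}
Let $U$ be a solution with a possibly random initial value, and suppose that
\[
\sup_x\|U_0(x)\|_p\le M_p\ \text{ for all }p,\qquad \mu:=\int e^{|x|}\,\EE U_0(x)\,\dd x<\infty .
\]
Let $\mathcal D=[T/2,T]\times\RR^d$. If $U_0=f$ is supported in $B(0,R_f)$, we also allow $\mathcal D=[0,T]\times\{|x|\ge R_f+4\}$. With $\vartheta:=\gamma/(2\gamma+d+1)$, put
\[
\HH:=\sup_{(t,x)\in\mathcal D}e^{\vartheta|x|/2}\Big(U_t(x)+\sup_{0<|y-x|\le1}\frac{|U_t(y)-U_t(x)|}{|y-x|^\gamma}\Big).
\]
Then $\EE\HH\le C\mu^\vartheta$, where $C$ depends on the initial value only through $(M_p)$, or through $f$ in the second case.
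\end{lemma}

\begin{proof}
Let $I$ be the time interval of $\mathcal D$. Consider the boxes $Q_z=I\times B(z,2)$ with $z\in d^{-1}\ZZ^d$, restricted to $|z|\ge R_f+3$ in the second case. On these boxes $P_tU_0$ is smooth, and its first derivatives have uniformly bounded moments. By \eqref{eq:holder}, \eqref{eq:moments} and Kolmogorov's criterion, $\EE\|U\|_{C^{2\gamma}(Q_z)}\le C$. By \eqref{eq:moments}, $\EE\|U\|_{L^1(Q_z)}\le C\mu e^{-|z|}$. The interpolation inequality
\[
\|U\|_{C^\gamma(Q_z)}\le C\|U\|_{C^{2\gamma}(Q_z)}^{1-\vartheta}\|U\|_{L^1(Q_z)}^{\vartheta}
\]
and H\"older's inequality give $\EE\|U\|_{C^\gamma(Q_z)}\le C\mu^\vartheta e^{-\vartheta|z|}$. Multiply by $e^{\vartheta|z|/2}$ and sum over $z$.
\end{proof}

In particular, if $U_0=f$, then $U$ a.s.\ decays exponentially in $x$, uniformly for $t\le T$. Thus $\sup_xU_t(x)$ and $\int U_t$ are finite and continuous in $t$. By \eqref{eq:moments}, $e^{-Lt}\int U_t$ is a nonnegative supermartingale, so $U_t\equiv0$ for all $t\geq\zeta$.

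\subsection{Comparison for linear equations}
Let $\kappa$ and $\theta$ be bounded predictable fields. For a bounded continuous $\FF_0$-measurable initial value, the equation
\begin{equation}\label{eq:linear}
\partial_tw=\tfrac12\Delta w+\kappa w+\theta w\dot W
\end{equation}
has a unique mild solution with bounded second moments, by Picard iteration and \eqref{eq:BDG}. It is continuous by \eqref{eq:holder}. For white noise the next fact is contained in \cite{Shiga}.

\begin{lemma}\label{lem:comp}
If $w_0\ge0$, then $w\ge0$ a.s.
\end{lemma}

\begin{proof}
Take an orthonormal basis $(h_k)\subset C_c^\infty$ of the Hilbert space with squared norm $\mathcal Q$. Let $\Pi_n$ project onto its first $n$ vectors, and let $B^k=W(h_k)$. Let $w^n$ solve \eqref{eq:linear} with $\Pi_n$ applied to the stochastic integrand, that is,
\[
\dd w^n=(\tfrac12\Delta w^n+\kappa w^n)\,\dd t+\sum_{k\le n}\theta\,(\Gamma*h_k)\,w^n\,\dd B^k .
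\]
This equation has bounded coefficients and finitely many Brownian motions. The classical maximum principle \cite{Kry07} gives $w^n\ge0$; it follows from It\^o's formula for the square of a weighted $L^2$ norm of the negative part.

Since $\Pi_n$ is a contraction, the second moments of $w^n$ are bounded uniformly in $n$. Let $D(t)=\sup_x\limsup_n\|w^n_t(x)-w_t(x)\|_2^2$. By dominated convergence,
\[
\EE\int_0^t\mathcal Q\big((1-\Pi_n)[p_{t-s}(x-\cdot)\theta_sw_s]\big)\dd s\longrightarrow0 .
\]
The reverse Fatou lemma then yields $D(t)\le C\int_0^t(t-s)^{-\alpha/2}D(s)\,\dd s$. Hence $D=0$, and $w\ge0$.
\end{proof}

\section{Propagation of positivity: proof of Theorem~\ref{thm:main}(i) and (iii)}\label{sec:positive}

\subsection{Losses along paths}
In this subsection $w$ solves \eqref{eq:linear} and takes its values in a compact subset of $(0,\infty)$. The constants depend only on $d$, $\alpha$ and $p$. Define the \emph{loss} at $(t,x)$ on scale $r$ by
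\[
\LL_r(t,x):=\log^+\frac{\min_{B(x,r)}w_t}{\min_{[t+r^2,\,t+2r^2]\times B(x,3r)}w}.
\]
An \emph{$r$-path of length $n$} is a sequence $(t_j,x_j)_{0\le j<n}$ with $r^2\le t_{j+1}-t_j\le2r^2$ and $|x_{j+1}-x_j|\le2r$. Since $B(x_{j+1},r)\subset B(x_j,3r)$, we have
\begin{equation}\label{eq:chain}
w_t(x)\ge\exp\Big(-\sum_{j<n}\LL_r(t_j,x_j)\Big)\min_{B(x_0,r)}w_{t_0}
\end{equation}
whenever $r^2\le t-t_{n-1}\le2r^2$ and $|x-x_{n-1}|\le3r$. We shall use the lattice $\mathbb G_r:=(r/d)\ZZ^d$, which meets every ball of radius $r/2$.

\begin{lemma}\label{lem:step}
There is $c_0>0$ such that, if $|\kappa|\le\delta r^{-2}$ and $|\theta|\le\delta r^{-1/\nu}$ with $\delta\le1$, then
\[
\PP(\LL_r(t,x)>c_0\,|\,\FF_t)\le C_p\delta^p\qquad\text{for all }p\ge2 .
\]
\end{lemma}

\begin{proof}
By scaling, assume $r=1$ and $(t,x)=(0,0)$. The hypotheses persist after conditioning on an event of $\FF_0$, so it suffices to bound the unconditional probability.

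Fix a continuous $\chi$ with $\one_{B(0,1/2)}\le\chi\le\one_{B(0,1)}$, and let $\tilde w$ solve \eqref{eq:linear} from $\chi$. Lemma~\ref{lem:comp} and linearity give $w\ge(\min_{B(0,1)}w_0)\,\tilde w$. The moments of $\tilde w$ on $[0,2]\times\RR^d$ are bounded by constants. By \eqref{eq:holder} and Kolmogorov's criterion,
\[
\Big\|\max_{[0,2]\times B(0,3)}|\tilde w_t(x)-P_t\chi(x)|\Big\|_p\le C_p\delta .
\]
Define $c_0$ by $2e^{-c_0}=\min_{[1,2]\times B(0,3)}P_t\chi(x)$, and apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lem:path}
There is $A\ge1$ with the following property. Suppose $|\kappa|\le r^{-2}$ and $|\theta|\le r^{-1/\nu}$. Then every deterministic $r$-path of length $n$ with time steps $2r^2$ satisfies
\[
\PP\Big(\sum_{j<n}\LL_r(t_j,x_j)>An\Big)\le C_pn^{-p}\qquad\text{for all }p\ge2 .
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:lossmoments}
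\EE[\LL_r(t,x)^p\,|\,\FF_t]\le C_p\qquad\text{for all }p\geq 1.
\end{equation}
By scaling, assume $r=1$ and $(t,x)=(0,0)$. For an integer $m\ge3$, Lemma~\ref{lem:step} applies on scale $1/m$ with $\delta=m^{-1/\nu}$. Consider the $(1/m)$-paths
\[
\Big(\frac j{m^2},\frac{jy}{n-1}\Big)_{0\le j<n},\qquad m^2\le n<2m^2,\quad y\in\mathbb G_{1/m}\cap B(0,4).
\]
Together they contain at most $Cm^{d+4}$ points, and every point of $[1,2]\times B(0,3)$ is reached by one of them in the sense of \eqref{eq:chain}. If the loss is at most $c_0$ at all these points, then $\LL_1(0,0)\le2c_0m^2$. Hence
\[
\PP(\LL_1(0,0)>2c_0m^2\,|\,\FF_0)\le C_pm^{d+4-p/\nu}.
\]
As $p$ is arbitrary, \eqref{eq:lossmoments} follows.

Along the given path, $\LL_r(t_j,x_j)$ is measurable at time $t_j+2r^2=t_{j+1}$. The variables $\LL_r(t_j,x_j)-\EE[\LL_r(t_j,x_j)\,|\,\FF_{t_j}]$ are therefore martingale differences, bounded in every $L^p$. By Burkholder's inequality, their sum has $L^{2p}$ norm at most $C_p\sqrt n$. The conditional means are at most the constant $C_1$ of \eqref{eq:lossmoments}, so we may take $A=C_1+1$.
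\end{proof}

\subsection{From one level to the next}
Put $n_k:=\lfloor H_k/(2A)\rfloor$. Let $(r_k)$ be any deterministic sequence such that
\begin{equation}\label{eq:admissible}
0<r_k\le c_*\ell_{k+1},\qquad r_k\to0 .
\end{equation}
Call $k$ \emph{active} if $r_k\ge H_k^{-2}$. The inactive indices contribute a finite amount to both $\sum n_kr_k$ and $\sum n_kr_k^2$.

\begin{proposition}\label{prop:spread}
Almost surely, for every $T$ and all sufficiently large active $k$, the following holds. Let $0\le s_1\le s_2\le T$, $\rho\ge2r_k$ and $|z|+\rho\le H_k$. If $U\ge\eps_k$ on $[s_1,s_2]\times B(z,\rho)$, then
\[
U\ge\eps_{k+1}\quad\text{on}\quad\big[s_1+2n_kr_k^2,\ (s_2+n_kr_k^2)\wedge T\big]\times B(z,\rho+n_kr_k).
\]
\end{proposition}

\begin{proof}
Fix integers $T$ and $N>\sup f$, and let $\tau_N=\inf\{t:\sup_xU_t(x)\ge N\}$. Let $U^N$ equal $U$ up to $\tau_N$ and follow the heat flow afterwards. Since $\tau_N\to\infty$ a.s., it suffices to prove the statement for $U^N$.

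The field $w=U^N+\eps_{k+1}$ takes its values in $[\eps_{k+1},N+1]$. It solves \eqref{eq:linear} with
\[
\kappa=\one_{\{t\le\tau_N\}}\frac{b(U)}{w},\qquad\theta=\one_{\{t\le\tau_N\}}\frac{\sigma(U)}{w}.
\]
Write $r=r_k$ and $n=n_k$. By \eqref{eq:up}, $|\theta|\le r^{-1/\nu}$. For large $k$, also $|\kappa|\le L(1+N)\le r^{-2}$.

Consider all $r$-paths of length $n$ that have time steps $2r^2$ and equal space steps, start at a time in $r^2\ZZ\cap[0,T]$, and have both spatial endpoints in $\mathbb G_r\cap B(0,2H_k)$. For active $k$, their number is bounded by a fixed power of $H_k$. By Lemma~\ref{lem:path} and the Borel--Cantelli lemma, a.s.\ for all large active $k$, the total loss along each of them is at most $An\le H_k/2$.

Let $(t,x)$ belong to the target cylinder. Choose $t_0\in r^2\ZZ$ with
\[
t-2nr^2\le t_0\le t-(2n-1)r^2,
\]
so that $t_0\in[s_1,s_2]$. There is $x'\in B(z,\rho-2r)$ with $|x-x'|\le(n+2)r$. Choose $x_0,y\in\mathbb G_r$ within $r/2$ of $x'$ and $x$ respectively. Then $B(x_0,r)\subset B(z,\rho)$, and $|y-x_0|\le(n+3)r\le2(n-1)r$ once $n\ge5$. The path from $(t_0,x_0)$ to $y$ is thus among those considered, and \eqref{eq:chain} gives
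\[
w_t(x)\ge e^{-H_k/2}\eps_k\ge2\eps_{k+1}.
\]
Therefore $U^N_t(x)\ge\eps_{k+1}$.
\end{proof}

\begin{corollary}\label{cor:spread}
Suppose in addition that $\sum_kH_kr_k^2<\infty$. Almost surely, for every $t\in(0,\zeta)$ there is a finite $\Xi$ such that, for all large $k$,
\[
U_t(x)\ge\eps_k\qquad\text{whenever}\quad|x|\le\sum_{j<k}n_jr_j-\Xi .
\]
\end{corollary}

\begin{proof}
Work on the event of Proposition~\ref{prop:spread}, and let $t\in(0,\zeta)$. By continuity, $U$ is bounded below by a positive number on some cylinder $[s,t]\times B(z,\rho)$ with $s<t$. Choose $k_0$ so large that this number exceeds $\eps_{k_0}$, that $\sum_{k\ge k_0}2n_kr_k^2\le t-s$, and that, for all $k\ge k_0$,
\[
2r_k\le\rho\wedge1,\qquad|z|+\rho\le H_k/2,
\]
and the proposition applies with $T=t$ whenever $k$ is active.

Apply the proposition successively for $k=k_0,k_0+1,\dots$, keeping the same cylinder when $k$ is inactive. The time interval always contains $t$. Before step $k$, the radius has grown by at most $\sum_{j<k}H_j/2\le H_k/2$, so the size restriction is respected. At that point $U_t\ge\eps_k$ on the ball with centre $z$ and radius $\rho+\sum n_jr_j$, the sum being over active $j\in[k_0,k)$. This sum differs from $\sum_{j<k}n_jr_j$ by a bounded amount.
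\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:main}(iii).}
Take $r_k=\min(c_*\ell_{k+1},1/H_k)$. Then \eqref{eq:admissible} holds and $\sum H_kr_k^2<\infty$. If $\II_1=\infty$, then $\sum H_kr_k=\sum\min(c_*H_k\ell_{k+1},1)=\infty$ by \eqref{eq:condense}. The balls in Corollary~\ref{cor:spread} then exhaust $\RR^d$. \qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:main}(i).}
If $\II_2=\infty$, then $\II_1=\infty$, so by (iii) it suffices to prove that $\zeta=\infty$ a.s. The series $\sum H_k\ell_{k+1}^2$ diverges. Any divergent series of positive terms dominates a divergent series whose terms tend to zero. We can thus choose $(r_k)$ satisfying \eqref{eq:admissible}, with $H_kr_k^2\to0$ and $\sum H_kr_k^2=\infty$.

Fix $T$. Since $f\ne0$, there is a cylinder $[0,s]\times B(z,\rho)$ with $s\in(0,T)$ on which $U\ge\eps_k$ for all large $k$. For large $k$ we also have $2n_kr_k^2\le s$. Suppose $U\ge\eps_k$ on $[0,s']\times B(z,\rho)$ for some $s'\in[s,T]$ and a large active $k$. By Proposition~\ref{prop:spread}, $U\ge\eps_{k+1}$ on
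\[
[0,(s'+n_kr_k^2)\wedge T]\times B(z,\rho).
\]
The sum of $n_kr_k^2$ over active $k$ diverges, so we reach $T$ after finitely many steps. Hence $\zeta>T$. \qed

\section{Dissipation: proof of Theorem~\ref{thm:main}(ii), (iv) and Theorem~\ref{thm:profile}}\label{sec:vanish}

\subsection{A Lyapunov functional}
Let $\phi(x)=\exp(-\sqrt{1+|x|^2})$, so that
\[
\phi\le e^{-|x|},\qquad|\nabla\phi|\le\phi,\qquad\Delta\phi\le\phi .
\]
For $r>0$ put $\phi_r=r^{-d}\phi(\cdot/r)$. Let $\psi>0$ be a weight satisfying $\psi(x)\le e^{|x-y|/(4r)}\psi(y)$ for all $x,y$. For functions $v\ge0$, define
\[
V(v):=\int\psi\,\sqrt{\phi_r*v}\ \dd x .
\]

\begin{lemma}\label{lem:lyap}
There is $K=K(d,\alpha)$ with the following property. Let $Lr^2\le1$, let $F\subset\RR^d$ be a Borel set, and let $\tau$ be a stopping time with values in $[s,T]$. Suppose that $\sup_{t\le T}\EE V(U_t)<\infty$ and that
\[
\sigma(U)\ge Kr^{-1/\nu}U\qquad\text{on }[s,\tau)\times F^c .
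\]
Then, for $0\le\lambda\le r^{-2}$,
\[
\EE\big[e^{\lambda(\tau-s)}V(U_\tau)\big]\le\EE V(U_s)+4r^{-2}\int_s^Te^{\lambda(t-s)}\,\EE V(U_t\one_F)\,\dd t .
\]
\end{lemma}

\begin{proof}
By scaling, we may assume that $r=1$ and $s=0$, that the drift is at most $U$, and that $\sigma(U)\ge KU$ on $[0,\tau)\times F^c$. Put $m_t=\phi*U_t$. For fixed $x$, $m_t(x)$ is a continuous semimartingale. Its drift is at most $\frac32m_t(x)$, and its quadratic variation has rate
\[
q_t(x)=\mathcal Q\big(\phi(x-\cdot)\sigma(U_t)\big).
\]
Apply It\^o's formula to $e^{\lambda t}\sqrt{m_t(x)+\delta}$, take expectations, let $\delta\downarrow0$, and integrate against $\psi$. This gives
\begin{equation}\label{eq:ito}
\EE[e^{\lambda\tau}V(U_\tau)]+\frac18\,\EE\!\int_0^\tau\! e^{\lambda t}\!\int\psi\,m_t^{-3/2}q_t\,\dd x\,\dd t\le\EE V(U_0)+\Big(\lambda+\frac34\Big)\EE\!\int_0^\tau\! e^{\lambda t}V(U_t)\,\dd t .
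\end{equation}
Here the integrand involving $q_t$ is read as $0$ when $U_t\equiv0$. At all other times, $m_t>0$ everywhere.

Fix $t<\tau$ with $U_t\not\equiv0$ and $V(U_t)<\infty$, and drop $t$ from the notation. Put $a(x)=\int_{B(x,1)}U\one_{F^c}$. There is $c_1>0$ such that
\begin{equation}\label{eq:q}
q(x)\ge c_1\Big(\int_{B(x,1)}\sigma(U)\Big)^2\ge c_1K^2a(x)^2 .
\end{equation}
For white noise, the first inequality is Cauchy--Schwarz. For Riesz noise, it holds because $\Gamma\ge2^{-\alpha}$ on $B(0,2)$ and $\sigma\ge0$.

Since $\phi\le C\phi*\one_{B(0,1)}$, we have $m\le C\phi*a+\phi*(U\one_F)$. Dividing by $\sqrt m$ and using $m\ge\phi*(U\one_F)$, we obtain
\[
\sqrt m\le Cm^{-1/2}(\phi*a)+\sqrt{\phi*(U\one_F)} .
\]
As $|\nabla\phi|\le\phi$, we have $m(x)^{-1/2}\le e^{|x-y|/2}m(y)^{-1/2}$. Together with the assumption on $\psi$, this yields
\[
\int\psi\,m^{-1/2}(\phi*a)\le\Big(\int e^{3|z|/4}\phi(z)\,\dd z\Big)\int\psi\,m^{-1/2}a .
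\]
Hence, for a constant $C_2=C_2(d)$,
\[
V(U)\le C_2\int\psi\,m^{-1/2}a+V(U\one_F)\le\frac12V(U)+\frac{C_2^2}2\int\psi\,m^{-3/2}a^2+V(U\one_F).
\]
Choose $K$ such that $c_1K^2=16C_2^2$. By \eqref{eq:q},
\[
\frac18\int\psi\,m^{-3/2}q\ge2V(U)-4V(U\one_F).
\]
Insert this in \eqref{eq:ito}, and use $\lambda+\frac34\le2$.
\end{proof}

In the rest of this section we assume $\II_2<\infty$, and we take
\[
r_k:=\max\big((KL)^\nu\ell_k,\ H_k^{-2}\big).
\]
By \eqref{eq:condense}, $\sum H_kr_k^2<\infty$, and in particular $r_k\to0$. By \eqref{eq:low},
\begin{equation}\label{eq:good}
\sigma(u)\ge Kr_k^{-1/\nu}u\qquad\text{for }u\le\eps_k .
\end{equation}

We also need to pass from $V$ to pointwise values. Let $\mathcal D$ and $\HH$ be as in Lemma~\ref{lem:reg}, let $V$ be defined with $r=r_k$, and put $A_1:=2+d/\gamma$. For all $k$ beyond a deterministic threshold, on the event $\{\HH\le H_k\}$,
\begin{equation}\label{eq:point}
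(t,x)\in\mathcal D\ \text{ and }\ U_t(x)\ge\eps_{k+1}\quad\Longrightarrow\quad V(U_t)\ge\psi(x)\,e^{-A_1H_k}.
\end{equation}
Indeed, $U_t\ge\eps_{k+1}/2$ on $B(x,\rho)$, where $\rho=(\eps_{k+1}/(2H_k))^{1/\gamma}\le r_k$. Therefore $\phi_{r_k}*U_t\ge c\,\eps_{k+1}\rho^d$ on $B(x,r_k)$, and
\[
V(U_t)\ge c\,\psi(x)\,r_k^d\,(\eps_{k+1}\rho^d)^{1/2}.
\]
The right-hand side is at least $c\,\psi(x)e^{-(1+d/\gamma)H_k}$ times a fixed negative power of $H_k$, which gives \eqref{eq:point}.

\subsection{Decay in space}
\begin{proposition}\label{prop:space}
Fix $T$. Given $k_0$, put $R_{k_0}=H_{k_0}^2$ and $R_{k+1}=R_k+4(A_1+2)H_kr_k$ for $k\geq k_0$. With probability tending to $1$ as $k_0\to\infty$,
\[
U\le\eps_k\quad\text{on }[0,T]\times\{|x|\ge R_k\}\qquad\text{for all }k\ge k_0 .
\]
\end{proposition}

\begin{proof}
Use Lemma~\ref{lem:reg} with $\mathcal D=[0,T]\times\{|x|\ge R_f+4\}$, and take $k_0$ large. Note that $R_k\le CH_k^2$. Let
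\[
\tau_k:=T\wedge\inf\Big\{t\geq 0:\sup_{|x|\ge R_k}U_t(x)>\eps_k\Big\}.
\]
On $\{\HH\le H_{k_0}\}$ we have $\tau_{k_0}=T$, because $H_{k_0}\exp(-\vartheta H_{k_0}^2/2)\le\eps_{k_0}$.

Fix $k\ge k_0$. We apply Lemma~\ref{lem:lyap} with $s=0$, $\lambda=0$ and
\[
r=r_k,\qquad F=B(0,R_k),\qquad\psi(x)=e^{(|x|-R_k)/(4r)},\qquad\tau=\tau_k\wedge\tau_{k+1}.
\]
The bound on $\sigma(U)$ holds by \eqref{eq:good}. By \eqref{eq:moments}, $\EE[\phi_r*U_t(x)]\le C_re^{-|x|/r}$, so $\sup_{t\le T}\EE V(U_t)<\infty$ by Jensen's inequality.

Both $f$ and $\EE[U_t\one_F]$ are at most $C\one_F$. Moreover,
\[
\phi_r*\one_F(x)\le C\exp\Big(-\frac{3(|x|-R_k)^+}{4r}\Big).
\]
By Jensen's inequality again, $V(f)$ and $\EE V(U_t\one_F)$ are at most $CR_k^d$. The lemma gives $\EE V(U_\tau)\le Cr_k^{-2}R_k^d$, which is bounded by a fixed power of $H_k$.

On $\{\tau_{k+1}<\tau_k\}$, there is $x$ with $|x|\ge R_{k+1}$ and $U_\tau(x)\ge\eps_{k+1}$. At this point, $\psi(x)\ge e^{(A_1+2)H_k}$. If also $\HH\le H_{k_0}$, then \eqref{eq:point} gives $V(U_\tau)\ge e^{2H_k}$. Markov's inequality yields
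\[
\PP(\HH\le H_{k_0},\ \tau_{k+1}<\tau_k)\le e^{-H_k}.
\]
Thus $\tau_k=T$ for all $k\ge k_0$, outside an event of probability at most $C/H_{k_0}+\sum_{k\ge k_0}e^{-H_k}$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:main}(iv).}
If $\II_1<\infty$, then $\II_2<\infty$ and $\sum H_kr_k<\infty$. So $R_k$ increases to a finite limit $R_\infty$. On the event of Proposition~\ref{prop:space}, $U$ vanishes on $[0,T]\times\{|x|\ge R_\infty\}$. Let $k_0\to\infty$, and then let $T$ run through the integers. \qed

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:profile}.}
Put $s_k=\sum_{j\le k}H_j\ell_j$, which tends to infinity. Let $\eps\in(\eps_{k+1},\eps_k]$, so that $\mathcal R(\eps)\asymp s_k$ by \eqref{eq:condense}.

For each $T$, the event of Proposition~\ref{prop:space} a.s.\ occurs for some $k_0$. On it, for $t\le T$ and large $k$,
\[
\{U_t\ge\eps\}\subset B(0,R_{k+1}),\qquad R_{k+1}\le H_{k_0}^2+C(s_k+1).
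\]
For the other inclusion, apply Corollary~\ref{cor:spread} to the sequence $(c_*\ell_{k+1})$. Its hypotheses hold because $\II_2<\infty$. It shows that $U_t\ge\eps_k\ge\eps$ on $B(0,cs_k-\Xi')$ for large $k$, with $\Xi'$ finite. In both bounds, the constant multiplying $s_k$ is independent of $f$ and $T$. The additive terms are negligible as $k\to\infty$. \qed

\subsection{Extinction}
\begin{proposition}\label{prop:small}
Fix $T>0$ and $(M_p)$. Among the solutions with random initial values considered in Lemma~\ref{lem:reg}, we have $\PP(U_T\not\equiv0)\to0$ uniformly as $\mu\to0$.
\end{proposition}

\begin{proof}
Assume $\mu\le1$, and use Lemma~\ref{lem:reg} with $\mathcal D=[T/2,T]\times\RR^d$. Put $t_{k_0}=T/2$ and
\[
t_{k+1}=t_k+(A_1+2)H_kr_k^2 .
\]
For large $k_0$, we have $\sup_kt_k<T$. Let
\[
\tau_k:=T\wedge\inf\Big\{t\ge t_k:\sup_xU_t(x)>\eps_k\Big\}.
\]
On $\{\HH\le\eps_{k_0}\}$ we have $\tau_{k_0}=T$.

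Apply Lemma~\ref{lem:lyap} with $s=t_k$, $r=r_k\leq1/2$, $\lambda=r^{-2}$, $F=\emptyset$, $\psi=1$ and $\tau=\tau_k\wedge\tau_{k+1}$. By the Jensen and Cauchy--Schwarz inequalities and \eqref{eq:moments},
\[
\EE V(U_t)\le C\Big(\int e^{|x|}\,\phi_r*\EE U_t\,\dd x\Big)^{1/2}\le C,\qquad t\le T .
\]
Hence $\EE[e^{(\tau-t_k)/r^2}V(U_\tau)]\le C$. On $\{\HH\le1,\ \tau_{k+1}<\tau_k\}$ we have $\tau\ge t_{k+1}$ and $\max_xU_\tau(x)\ge\eps_{k+1}$. By \eqref{eq:point}, the variable inside the expectation is then at least $e^{2H_k}$. This event therefore has probability at most $Ce^{-2H_k}$.

If $\tau_k=T$ for all $k\geq k_0$, then $U_T\equiv0$. Consequently,
\[
\PP(U_T\not\equiv0)\le\frac{C\mu^\vartheta}{\eps_{k_0}}+C\sum_{k\ge k_0}e^{-2H_k}.
\]
Let $\mu\to0$, and then $k_0\to\infty$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:main}(ii).}
We make the solution small by an equivalent change of measure. For $R>0$, choose $\chi\in C_c^\infty$ with $\chi\ge0$ and $\Gamma*\chi\ge1$ on $B(0,R)$. For $\Lambda>0$ and $s\le T/2$, let $\QQ_s$ have density
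\[
\exp\Big(-\Lambda\int_0^s\!\!\int\chi\,\dd W-\frac12\Lambda^2s\,\mathcal Q(\chi)\Big)
\]
with respect to $\PP$. The density has all moments. By Girsanov's theorem, under $\QQ_s$ the field $U$ solves \eqref{eq:SHE} with the additional drift $-\Lambda(\Gamma*\chi)\sigma(U)\one_{\{t\le s\}}$. This drift is nonpositive, so \eqref{eq:moments} holds with constants independent of $R$, $\Lambda$ and $s$.

Take expectations in the mild equation under $\QQ_{T/2}$ and integrate in space. Since $U_{T/2}\ge0$, we get
\[
\Lambda\int_0^{T/2}\EE^{\QQ_{T/2}}\int_{B(0,R)}\sigma(U_t)\,\dd x\,\dd t\le e^{LT/2}\int f .
\]
The measures $\QQ_s$ and $\QQ_{T/2}$ agree on $\FF_s$. So there is a deterministic $s\in(0,T/2)$ with
\[
\EE^{\QQ_s}\int_{B(0,R)}\sigma(U_s)\,\dd x\le C/\Lambda .
\]
For $0<\delta<1$ and $u\geq0$, we have $u\le\delta+\delta u^2+C_\delta\,\sigma(u)$, because $\sigma$ is bounded below on $[\delta,1/\delta]$. Hence $\EE^{\QQ_s}\int_{B(0,R)}U_s\to0$ as $\Lambda\to\infty$, for fixed $R$. Outside $B(0,R)$ we use $\EE^{\QQ_s}U_s\le e^{Ls}P_sf$. Choosing first $R$ and then $\Lambda$ large, we can make $\int e^{|x|}\EE^{\QQ_s}U_s\,\dd x$ as small as we wish, while the moments of $U_s$ stay bounded.

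Under $\QQ_s$, the field $(U_{s+t})_{t\ge0}$ solves the original equation. Proposition~\ref{prop:small}, with horizon $T/2$, gives $\QQ_s(\zeta\le T)\ge1/2$ for a suitable choice of $R$ and $\Lambda$. Therefore $\PP(\zeta\le T)>0$. \qed

\section{Laplace duality and migration: proof of Theorem~\ref{thm:CBC}}\label{sec:dual}
Here the noise is white, $\sigma=\sqrt{2\Sigma}$ and $b=-\Psi$. The two integrals in Theorem~\ref{thm:CBC} converge together with $\II_2$ and $\II_1$ respectively.

\subsection{The dual system}
On $\delta\ZZ$, let $\mathsf Qv(x)=\frac12v(x)+\frac14v(x-\delta)+\frac14v(x+\delta)$. Define a field $X$, started from the restriction of $f$, as follows. In each period, the coordinates first evolve for a time $\mathsf h$ as independent diffusions
\[
\dd X(x)=b(X(x))\,\dd t+\delta^{-1/2}\sigma(X(x))\,\dd B(x),
\]
absorbed at $0$. Then $\mathsf Q$ is applied. At any time, only finitely many coordinates are nonzero.

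Since $\Psi'(0+)>-\infty$, the $\mathrm{CBC}(\Sigma/\delta,\Psi)$ does not explode. It therefore satisfies \eqref{eq:duality} with $\Sigma/\delta$ in place of $\Sigma$ \cite[Propositions~2.6 and~2.18]{FV}. By independence of the sites and the symmetry of $\mathsf Q$, one period of $Z$ is in Laplace duality with one period of $X$. Iterating with the Markov property, and writing $t_\delta=\mathsf h\lfloor t/\mathsf h\rfloor$, we get
\begin{equation}\label{eq:latticedual}
\EE\exp\big(-\langle Z_t^{\delta,n,J},f\rangle\big)=\EE\exp\Big(-n\delta\sum_{x\in J\cap\delta\ZZ}X_{t_\delta}(x)\Big).
\end{equation}

\begin{lemma}\label{lem:lattice}
Interpolate $X$ bilinearly between the points of $\mathsf h\ZZ_+\times\delta\ZZ$. As $\delta\to0$, these fields are tight for locally uniform convergence. Every limit point is a solution of \eqref{eq:SHE} started from $f$.
\end{lemma}

\begin{proof}
Let $j(s,t)$ be the number of multiples of $\mathsf h$ in $(s,t]$. Let $\mathsf K_{s,t}(x,y)$ be the kernel of $\mathsf Q^{j(s,t)}$ for $s\le t$, and zero for $s>t$. Then
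\[
X_t(x)=\mathsf K_{0,t}f(x)+\sum_y\int_0^t\mathsf K_{s,t}(x,y)\big[b(X_s(y))\,\dd s+\delta^{-1/2}\sigma(X_s(y))\,\dd B_s(y)\big].
\]
The symbol of $\mathsf Q$ is $\cos^2(\xi/2)$, which is at most $e^{-\xi^2/4}$ on $[-\pi,\pi]$. Parseval's identity gives $\delta^{-1}\sum_y\mathsf K_{s,t}(x,y)^2\le C(t-s)^{-1/2}$. As in \eqref{eq:moments}, all moments of $X$ are then bounded on $[0,T]\times\delta\ZZ$, uniformly in $\delta$. Moreover,
\begin{equation}\label{eq:latticemean}
\EE X_t\le e^{Lt}\,\mathsf K_{0,t}f .
\end{equation}

For grid points $(t,x)$ and $(t',x')$, put $\varrho=|x-x'|+|t-t'|^{1/2}$. Parseval's identity and the summation of a geometric series give
\[
\delta^{-1}\int_0^\infty\sum_y|\mathsf K_{s,t}(x,y)-\mathsf K_{s,t'}(x',y)|^2\,\dd s\le C\delta\int_{-\pi}^\pi\frac{1\wedge(\varrho\xi/\delta)^2}{\xi^2}\,\dd\xi\le C\varrho .
\]
This bounds the $L^p$ increments of the stochastic term by $C_p\sqrt\varrho$. For the drift term with $\varrho\le1$, use Cauchy--Schwarz on $\{|y-x|\le R\}$ and Chebyshev's inequality elsewhere. This gives the bound $C_p(\sqrt{R\varrho}+R^{-2})$ for $R\geq2$, and we take $R=2\varrho^{-1/5}$. The initial term converges locally uniformly to $P_tf$. Tightness follows from Kolmogorov's criterion.

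Let $\varphi\in C_c^\infty$, and write $(v,\varphi)_\delta=\delta\sum_xv(x)\varphi(x)$. Along the grid times $t$,
\[
(X_t,\varphi)_\delta-(f,\varphi)_\delta-\sum_{j\mathsf h<t}(X_{j\mathsf h},\mathsf Q\varphi-\varphi)_\delta-\int_0^t(b(X_s),\mathsf Q\varphi)_\delta\,\dd s
\]
is a martingale, and so is its square minus $\int_0^t(\sigma(X_s)^2,(\mathsf Q\varphi)^2)_\delta\,\dd s$. We have $(\mathsf Q\varphi-\varphi)/\mathsf h\to\varphi''/2$ uniformly. Within a period, each coordinate moves by $O(\sqrt\delta)$ in $L^p$. With the uniform moment bounds, it follows that every limit point solves the martingale problem of \eqref{eq:SHE}. The limit inherits the moment and increment bounds. On an enlarged probability space it is a mild solution, by the martingale representation theorem and \cite[Theorem~2.1]{Shiga}.
\end{proof}

\subsection{Passing to the limit}
By Lemma~\ref{lem:lattice} and a diagonal argument, every sequence of meshes tending to $0$ has a subsequence along which, for each rational $\lambda>0$, the field $X$ started from $\lambda f$ converges in law to a solution $U^\lambda$. Apply \eqref{eq:latticedual} to $\lambda f$. By \eqref{eq:latticemean}, the contribution of distant sites is uniformly small. The right-hand side therefore converges to $\EE\exp(-n\int_JU_t^\lambda)$. As $n\to\infty$, this decreases to $\PP(U^\lambda_t=0\text{ on }J)$.

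Laws on the compact space $[0,\infty]$ are determined by their Laplace transforms at positive rational arguments. So the iterated limit $Y_J$ exists, and
\begin{equation}\label{eq:Y}
\EE\,e^{-\lambda Y_J}=\PP(U_t^\lambda=0\text{ on }J).
\end{equation}
Along any other subsequence for which the limits $Y_J$ exist, a further extraction gives the same representation.

If $\II_2=\infty$, then \eqref{eq:Y} vanishes by Theorem~\ref{thm:main}(i), so $Y_J=\infty$ a.s. If $\II_2<\infty$, then \eqref{eq:Y} tends to $1$ as $\lambda\to0$ by Proposition~\ref{prop:small}, so $Y_J<\infty$ a.s. This proves (i).

If $\II_1=\infty$, then Theorem~\ref{thm:main}(iii) shows that \eqref{eq:Y} equals $\PP(U_t^\lambda\equiv0)$, whatever $J$ is. If $\II_1<\infty$, then Theorem~\ref{thm:main}(iv) shows that $\EE\exp(-Y_{[R,\infty)})\to1$ as $R\to\infty$. This proves (ii). \qed

\end{document}
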